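\documentclass[a4paper,12pt]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\an}{\mathrm{an}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
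\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\divi}{div}

\title[Entire curves in positive characteristic]
{On non-archimedean entire curves\\ in surfaces of general type\\
in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32P05; Secondary 14G17, 14J29, 11G09, 32Q45}
\keywords{Entire curve, Green--Griffiths--Lang conjecture, shtuka,
partial Frobenius}

\begin{document}

\begin{abstract}
A non-archimedean entire curve in a variety is a non-constant analytic map
from the affine line to it. Over every complete algebraically closed
non-archimedean field of positive characteristic, we prove two results.
(1) There is a smooth projective surface with ample canonical bundle which
contains no rational or elliptic curve and receives no non-constant morphism
from an abelian variety, but which has a Zariski dense entire curve. Thus the
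Green--Griffiths--Lang conjecture does not carry over to such fields, and
Cherry's conjecture fails there for surfaces of general type.
(2) This entire curve lifts to every finite \'etale cover of the surface.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\kk$ be an algebraically closed field which is complete for a
non-trivial non-archimedean absolute value, and let $X$ be a smooth
projective variety over $\kk$. An \emph{entire curve} in $X$ is a
non-constant morphism $f\colon \A^{1,\an}\to X^{\an}$ of rigid analytic
spaces. Every rational curve in $X$ gives one.

V.~G.~Berkovich \cite[Theorem~4.5.1]{Ber} proved that a curve of positive
genus has no entire curve, and W.~Cherry \cite{Ch94} proved the same for
abelian varieties. Cherry \cite{Ch94,Ch96} conjectured that $X$ has an entire
curve only if it contains a rational curve (see
\cite[Conjecture~1]{RV}, where no restriction is placed on the
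characteristic), and he treated several classes of surfaces in
\cite[\S VII.3]{Ch93}. T.~T.~H.~An, Cherry and J.~T.-Y.~Wang
\cite[\S 2]{ACW} showed, in every characteristic, that an entire curve is
never Zariski dense in a variety which has a non-constant rational map to an
abelian variety.

The central case is that of varieties of general type. Over $\mathbb{C}$,
M.~Green, P.~Griffiths \cite{GG} and S.~Lang \cite{Lang} conjectured that
these have no Zariski dense entire curve. M.~McQuillan \cite{McQ} proved this
for surfaces with $c_1^2>c_2$, and a recent preprint of B.~Guo, L.~Hou and
S.-Y.~Xie \cite{GHX} treats all surfaces. A projective variety is called
\emph{groupless} if every morphism to it from an abelian variety is constant.
The non-archimedean Green--Griffiths--Lang conjecture, stated in
characteristic zero by A.~Javanpeykar and A.~Vezzani
\cite[Conjecture~1.1]{JV}, predicts that every analytic map from a connected
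algebraic group to a groupless variety is constant. They proved it for
varieties having a proper model with groupless special fiber, and
J.~S.~Morrow \cite{Mor} proved it for surfaces of irregularity one.

In characteristic $p>0$, a surface of general type can be unirational
\cite{Shi}, so the question is of interest only after rational curves have
been excluded. We show that Zariski dense entire curves exist even when all
the usual algebraic sources of non-hyperbolicity are excluded.

\begin{thm}\label{thm:main}
Assume that $\kk$ has characteristic $p>0$. Then there is a smooth connected
projective surface $X$ over $\kk$ with the following properties.
\begin{enumerate}
\item The canonical divisor $K_X$ is ample, the cotangent bundle $\Omega_X$
is nef and big, and $c_1(X)^2=2c_2(X)$.
\item Every integral curve in $X$ has geometric genus at least $2$, and $X$
is groupless.
\item There is an entire curve $f\colon \A^{1,\an}\to X^{\an}$ with Zariski
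dense image. Moreover, $f$ is injective on $\kk$-points and its derivative
vanishes nowhere.
\end{enumerate}
\end{thm}

In particular, all subvarieties of $X$ are of general type. The theorem shows
that neither the Green--Griffiths--Lang conjecture nor McQuillan's theorem
extends to $\kk$, even for surfaces without rational curves. The surface is
defined over a global function field, and $f$ is defined over a local field
(see Remark~\ref{rem:field}). We also obtain the following statement, in
which the bound on the dimension is sharp by Berkovich's theorem.

\begin{cor}\label{cor:dim}
Assume that $\kk$ has characteristic $p>0$. For every $d\geq 2$, there is a
smooth projective groupless variety of dimension $d$ over $\kk$ which has
ample canonical bundle, contains no rational curve, and has an entire curve.
\end{cor}

These results do not bear on the conjecture of Javanpeykar and Vezzani in
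characteristic zero. One special feature of characteristic $p$ is that the
affine line has many finite \'etale covers, and one might expect our entire
curve to have large monodromy. In fact its monodromy is trivial.

\begin{thm}\label{thm:cover}
In Theorem~\ref{thm:main}, we can choose $X$ and $f$ so that $f$ lifts to
every connected finite \'etale cover $Y\to X$, through any given point of $Y$
above $f(0)$. In particular, every such $Y$ has a Zariski dense entire curve.
\end{thm}

Both theorems are deduced from a purely algebraic result. In characteristic
zero, a surjective endomorphism of a variety of general type has finite
order. In characteristic $p$, there can be an endomorphism which behaves like
the Frobenius morphism in one direction and is unramified in another. The
point is that its multiplier in the second direction can be transcendental.

\begin{thm}\label{thm:endo}
Let $\kk$ be any algebraically closed field of characteristic $p>0$, and let
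$\theta\in\kk$ be transcendental over $\Fp$. Then there are a smooth
connected projective surface $X$ satisfying \textup{(1)} and \textup{(2)} of
Theorem~\ref{thm:main}, a decomposition $T_X=L_1\oplus L_2$ into line
bundles, a $\kk$-morphism $\Phi\colon X\to X$, and a fixed point
$P\in X(\kk)$ of $\Phi$, such that
\begin{enumerate}
\item[(a)] $\Phi$ is a universal homeomorphism;
\item[(b)] $d\Phi$ is zero on $L_1$ and maps $L_2$ isomorphically onto
$\Phi^*L_2$;
\item[(c)] $d_P\Phi$ acts on the fiber of $L_2$ at $P$ as multiplication by
$\theta^{2n}$ for some $n\geq 1$.
\end{enumerate}
\end{thm}

When $|\theta|>1$, the point $P$ has an unstable curve, and this is the
entire curve of Theorem~\ref{thm:main}. Such parametrizations go back to
H.~Poincar\'e \cite{Poi}; for the local theory over non-archimedean fields,
see M.~Herman and J.-C.~Yoccoz \cite{HY} and H.~Gl\"ockner \cite{Glo}.

The surface $X$ is a moduli space of shtukas for a quaternion algebra over
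$\Fp(z)$, and $\Phi$ is an iterate of a partial Frobenius morphism. Shtukas
and their partial Frobenius morphisms are due to V.~G.~Drinfeld \cite{Dri}.
The moduli spaces which we use were constructed by L.~Lafforgue \cite{Laf},
and we rely on the properness criterion of E.~Lau \cite{Lau}. We place the
pole of the shtuka at an $\Fp$-rational point, so that the partial Frobenius
becomes a self-map, and we place the zero at a transcendental point. Hilbert
modular surfaces modulo $p$ have similar foliations and partial Frobenius
morphisms (see \cite{GdS}), but they are defined over finite fields, so no
multiplier can be transcendental there.

We proceed in the following order. In \S\ref{sec:moduli}, we introduce the
moduli surfaces, split their tangent bundles, and prove that their canonical
bundles are ample. In \S\ref{sec:frob}, we study the partial Frobenius and
use it to exclude rational curves, elliptic curves and abelian varieties. In
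\S\ref{sec:fixed}, we write down a periodic point and compute its multiplier,
which proves Theorem~\ref{thm:endo}. In \S\ref{sec:entire}, we construct the
entire curve and prove the remaining statements.

\section{Moduli surfaces of shtukas}\label{sec:moduli}

Until the end of \S\ref{sec:fixed}, no absolute value is used. We fix an
algebraically closed field $\kk$ of characteristic $p>0$ and an element
$\theta\in\kk$ transcendental over $\Fp$. The symbol $\equiv$ between divisor
classes means numerical equivalence.

\subsection{Notation}\label{sec:notation}

Let $C$ and $C'$ be projective lines over $\Fp$, with coordinates $z$ and
$u$, and let
\[
\pi\colon C'\to C,\qquad z=u+u^{-1}.
\]
This is a separable double cover, also when $p=2$. Let $x\in C(\Fp)$ be the
point $z=\infty$. Then $\pi^*x=x_0+x_\infty$, where $x_0$ and $x_\infty$ are
the points $u=0$ and $u=\infty$. Let $y\in C(\kk)$ be the point
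$z=\theta+\theta^{-1}$, and write $y^{p^i}$ for the point
$z=(\theta+\theta^{-1})^{p^i}$. All the points $y^{p^i}$ lie over the generic
point of $C$.

By the Chebotarev density theorem, we can choose a set $R$ of four closed
points of $C$ which are inert in $C'$. Note that $x\notin R$. Let $D$ be the
quaternion division algebra over $\Fp(z)$ ramified exactly at $R$. The field
$\Fp(u)$ splits $D$ at every place, so it embeds into $D$. We fix an
embedding and a maximal $\sO_C$-order $\sD\subset D$ containing
$\sB:=\pi_*\sO_{C'}$. The algebra $\sD$ is Azumaya outside $R$. Hence, by
Tsen's theorem, its pull-back $\sD_\kk$ to $C_\kk$ is a matrix algebra near
$x$ and near $y$.

For an $\Fp$-scheme $S$, we write $C\times S$ for the product over $\Fp$,
$\Fr_S$ for the absolute Frobenius, and $\sigma=\id_C\times\Fr_S$. By a
\emph{$\sD$-bundle} we mean a right $\sD\boxtimes\sO_S$-module on $C\times S$
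which is locally free of rank one. It is a vector bundle of rank $4$, and its
\emph{degree} is the degree of this vector bundle on the fibers over $S$.

\begin{defn}\label{def:shtuka}
A \emph{shtuka} over $S$ with \emph{pole} $a\colon S\to C\setminus R$ and
\emph{zero} $b\colon S\to C\setminus R$ is a diagram
\[
E\xrightarrow{\ j\ }E'\xleftarrow{\ t\ }\sigma^*E
\]
of injective homomorphisms of $\sD$-bundles, such that $\coker j$ and
$\coker t$ are vector bundles of rank $2$ on the graphs of $a$ and $b$
respectively. We put $\tau=j^{-1}t$, which is an isomorphism
$\sigma^*E\to E$ outside the two graphs.

Let $I\subset C\setminus R$ be a finite subscheme which $a$ and $b$ avoid. A
\emph{structure of level $I$} is a $\sD$-linear isomorphism
$\iota\colon\sD|_I\boxtimes\sO_S\to E|_{I\times S}$ such that
$\tau\circ\sigma^*\iota=\iota$.
\end{defn}

If the two graphs are disjoint, then $E'$ equals $E$ outside the pole and
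equals $\sigma^*E$ outside the zero, so the shtuka is determined by
$(E,\tau)$. We denote by $\Sht_I$ the stack of shtukas with a structure of
level $I$ and with $\deg E=\deg\sD$. The only facts which we take from the
theory of shtukas are the following.

\begin{thm}[Lafforgue, Lau]\label{thm:LL}
Let $I\subset J\subset C\setminus R$ be finite subschemes, possibly empty.
\begin{enumerate}
\item $\Sht_I$ is a Deligne--Mumford stack, and the morphism
$(a,b)\colon\Sht_I\to(C\setminus(R\cup I))^2$ is smooth of relative
dimension $2$.
\item Over $(C\setminus(R\cup J))^2$, the morphism $\Sht_J\to\Sht_I$ is
representable, finite, \'etale and surjective.
\item The morphism $(a,b)$ in \textup{(1)} is proper.
\end{enumerate}
\end{thm}

For (1) and (2), see \cite[Chapter~I, \S\S 2--3]{Laf}. By (2), it is enough
to have (3) for $I=\emptyset$, and this is \cite[Theorem~A]{Lau} (see also
\cite[\S 1]{CKP}). Indeed, for a quaternion algebra with one simple pole and
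one simple zero, Lau's condition is $\#R\geq 4$. His theorem concerns the
stack of shtukas of all degrees modulo an id\`ele of positive degree, which
contains $\Sht_\emptyset$ as an open and closed substack.

From now on, all levels avoid $R\cup\{x\}$. Let $M_I$ be the fiber of
$\Sht_I$ over the $\kk$-point $(x,y)$. Since $M_\emptyset$ is of finite type,
there is an integer $c\geq 0$ such that, at every geometric point of
$M_\emptyset$, the vector bundle $E$ on the projective line has the form
\begin{equation}\label{eq:bounded}
E\simeq\sO(e_1)\oplus\dots\oplus\sO(e_4),\qquad -c\leq e_i\leq c.
\end{equation}

\begin{lem}\label{lem:scheme}
If $\deg I>2c$, then $M_I$ is a smooth projective scheme of pure dimension
$2$ over $\kk$.
\end{lem}

\begin{proof}
An automorphism of a geometric point of $M_I$ is determined by an
automorphism $g$ of $E$ which is the identity on $I$. Then $g-1$ lies in
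$\Hom(E,E(-I))$, which is zero by \eqref{eq:bounded}. Hence $M_I$ is an
algebraic space. It is smooth and proper of dimension $2$ by
Theorem~\ref{thm:LL}, and such a space is a projective scheme
\cite[Chapter~V, \S 4]{Knu}.
\end{proof}

We fix such an $I$ and put $M=M_I$. It may be disconnected. We will see in
\S\ref{sec:fixed} that it is not empty.

\subsection{Splitting of the tangent bundle}

Let $(E,E',j,t,\iota)$ be the universal object on $C\times M$. For
$v\in C(\kk)$, we write $|_v$ for the restriction to $\{v\}\times M$. Put
\[
A=\coker j,\qquad B=\ker(t|_y).
\]
The graph of $y$ has trivial normal bundle, so $B\simeq\coker t$. We define
$A'$ and $B'$ by the exact sequences
\begin{equation}\label{eq:AB}
0\to A'\to E'|_x\to A\to 0,\qquad 0\to B\to(\sigma^*E)|_y\to B'\to 0.
\end{equation}
Each of $A,A',B,B'$ is a vector bundle of rank $2$ on $M$, with an action of
a fiber of $\sD_\kk$, that is, of the algebra of $2\times 2$ matrices over
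$\kk$. Thus each is a sum of two copies of a line bundle, and
\[
L_1:=\sHom_{\sD}(A',A),\qquad L_2:=\sHom_{\sD}(B,B')
\]
are line bundles. We put $\omega_i=-c_1(L_i)$.

The next lemma is a form of Drinfeld's argument for smoothness. It rests on
the vanishing of the differential of the Frobenius morphism.

\begin{lem}\label{lem:tangent}
There is a canonical isomorphism $T_M\simeq L_1\oplus L_2$. Moreover,
\[
K_M=\omega_1+\omega_2,\qquad \omega_1\equiv-c_1(A),\qquad
\omega_2\equiv c_1(B).
\]
\end{lem}

\begin{proof}
Let $S\subset M$ be open, let $S[\epsilon]$ be its trivial first order
thickening, and let $i\colon S\to S[\epsilon]$ and
$\rho\colon S[\epsilon]\to S$ be the natural maps. A section of $T_M$ over
$S$ is a deformation $(\tilde E,\tilde E',\tilde\jmath,\tilde t)$ of the
universal shtuka over $S[\epsilon]$; the level structure extends uniquely by
Theorem~\ref{thm:LL}~(2). Since $\Fr_{S[\epsilon]}=i\circ\Fr_S\circ\rho$,
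every deformation $\tilde E$ of $E$ has a functorial identification
\begin{equation}\label{eq:rigid}
\sigma^*\tilde E=\rho^*\sigma^*E.
\end{equation}
So a deformation of the shtuka is the same as a choice of a modification
$\tilde E'\supset\rho^*\sigma^*E$ along $y$ which lifts $E'$, followed by a
choice of a modification $\tilde E\subset\tilde E'$ along $x$ which lifts
$E$.

The first choice amounts to a $\sD$-stable subbundle $\ker(\tilde t|_y)$ of
$\rho^*((\sigma^*E)|_y)$ lifting $B$, and hence to a section of $L_2$. Since
$x\neq y$, the map $\tilde t$ and \eqref{eq:rigid} identify $\tilde E'|_x$
with $\rho^*(E'|_x)$. So the second choice amounts to a $\sD$-stable
subbundle of $\rho^*(E'|_x)$ lifting $A'$, and hence to a section of $L_1$.
The argument applies functorially to all trivial square-zero extensions of
$S$, so the resulting bijection is $\sO_S$-linear. This gives
$T_M\simeq L_1\oplus L_2$ and $K_M=\omega_1+\omega_2$.

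The classes $c_1(E'|_v)$ for $v\in C(\kk)$ are algebraically equivalent to
each other, and they vanish for $v\in I(\kk)$ because of the level structure.
The same holds for $\sigma^*E$. Thus $c_1(A')\equiv-c_1(A)$ and
$c_1(B')\equiv-c_1(B)$ by \eqref{eq:AB}. The last two formulas now follow
from $2c_1(L_1)=c_1(A)-c_1(A')$ and $2c_1(L_2)=c_1(B')-c_1(B)$.
\end{proof}

\subsection{Ampleness of the canonical bundle}

We map a cover of $M$ to a Grassmann variety by means of a level structure,
as is usual in the construction of moduli of shtukas (see \cite{Dri,Var}),
and we compare the Pl\"ucker class with $K_M$.

\begin{prop}\label{prop:ample}
The divisor $K_M$ is ample.
\end{prop}

\begin{proof}
\emph{Step 1.}
Let $\pr\colon C\times M\to M$ be the projection, and let $m\geq c$. By
\eqref{eq:bounded}, we have $R^1\pr_*E(m)=0$, and $V_m:=\pr_*E(m)$ is a
vector bundle whose formation commutes with base change. In particular,
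$\pr_*(\sigma^*E(m))=\Fr_M^*V_m$. Thus $j$ and $t$ give exact sequences
\[
0\to V_m\to\pr_*E'(m)\to A\to 0,\qquad
0\to\Fr_M^*V_m\to\pr_*E'(m)\to B\to 0.
\]
Comparing first Chern classes and using Lemma~\ref{lem:tangent}, we get
\begin{equation}\label{eq:V}
(p-1)\,c_1(V_m)=c_1(A)-c_1(B)\equiv-K_M\qquad(m\geq c).
\end{equation}

\emph{Step 2.}
Choose a level $J\supset I$ with $\deg J>2c+1$, and pull everything back to
the finite \'etale cover $M_J$ of $M$. For $m\in\{c,c+1\}$, the restriction
map $V_m\to\pr_*(E(m)|_{J\times M_J})$ is injective on every fiber by
\eqref{eq:bounded}, and its target is trivialized by the level structure.
Hence $V_c$ and $V_{c+1}$ are subbundles of trivial bundles on $M_J$. In
particular, $\det V_c^\vee$ is globally generated. By \eqref{eq:V}, it is
enough to show that it is ample on $M_J$. For this, let $\Gamma\to M_J$ be a
morphism from a smooth connected projective curve with
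$\deg V_c|_\Gamma=0$. We must show that it is constant.

\emph{Step 3.}
By \eqref{eq:V}, we also have $\deg V_{c+1}|_\Gamma=0$. A subbundle of degree
zero of a trivial bundle on $\Gamma$ is trivial. So $V_c|_\Gamma$ and
$V_{c+1}|_\Gamma$ are trivial. The resolution of the diagonal of
$\PP^1\times\PP^1$ gives an exact sequence
\[
0\to\sO(-1)\boxtimes V_c|_\Gamma\to\sO\boxtimes V_{c+1}|_\Gamma
\to E(c+1)|_{C\times\Gamma}\to 0.
\]
Since $H^0(\Gamma,\sO_\Gamma)=\kk$, the pull-back of coherent sheaves along
$C\times\Gamma\to C_\kk$ is fully faithful. Hence the first arrow is a
pull-back from $C_\kk$, and so is the vector bundle $E|_{C\times\Gamma}$.
Then $\sigma^*E|_{C\times\Gamma}$ is a pull-back as well. By full
faithfulness again, the action of $\sD$, the homomorphism
$\tau\colon\sigma^*E\to E(x)$, and the level structure all come from $C_\kk$.
Thus all points of $\Gamma(\kk)$ define the same point of $M_J$.
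\end{proof}

\section{The partial Frobenius and curves of small genus}\label{sec:frob}

This section constructs the endomorphism of $M$ and derives from it
properties (1) and (2) of Theorem~\ref{thm:main}.

Let $(E,\tau,\iota)$ be an object of $M$ over a $\kk$-scheme $S$, and put
$E_i=(\sigma^i)^*E$. Since $x$ is $\Fp$-rational, $E_i$ is a shtuka with pole
$x$ and zero $y^{p^i}$. The map $\tau$ and its pull-backs identify any finite
number of the $E_i$ over a punctured neighborhood of $x$. Near $x$, they give
a chain
\begin{equation}\label{eq:chain}
E_0\subset E_1\subset E_2\subset\cdots,\qquad
E_{i+1}/E_i=(\Fr_S^i)^*A.
\end{equation}
For $i,k\geq 0$, let $E[i,k]$ be the $\sD$-bundle obtained by gluing $E_i$
outside $x$ with $E_k$ near $x$. Then $\sigma^*E[i,k]=E[i+1,k+1]$. By
\eqref{eq:chain}, the map $(\sigma^i)^*\tau$ makes $E[i,k]$ a shtuka with
pole $x$ and zero $y^{p^i}$. It has the level structure $(\sigma^i)^*\iota$,
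and its degree is $\deg E+2(k-i)$. Twisting a shtuka by $\sO_C(\pm x)$ gives
a shtuka with the same pole, zero and level structure, and changes the degree
by $\pm4$.

\begin{defn}\label{def:phi}
We define a $\kk$-morphism $\phi\colon M\to M$ by
\[
\phi(E)=E[0,2](-x).
\]
\end{defn}

Thus $\phi$ is the square of Drinfeld's partial Frobenius at the pole,
twisted so as to preserve the degree. It does not change $(E,\tau,\iota)$
outside $x$.

\begin{lem}\label{lem:phi}
The morphism $\phi$ has the following properties.
\begin{enumerate}
\item $\phi^*\omega_1\equiv p^2\omega_1$, and $\phi^*L_2=L_2$ canonically.
\item $d\phi$ is zero on $L_1$, and on $L_2$ it is the identification
$L_2=\phi^*L_2$ of \textup{(1)}.
\item $\phi$ is a finite universal homeomorphism, and its degree on each
connected component of $M$ is $p$ or $p^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eq:chain}, we have $\phi^*A\simeq(\Fr_M^2)^*A$, so the first
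formula follows from Lemma~\ref{lem:tangent}. The second holds because $B$
and $B'$ depend only on the shtuka outside $x$.

(2) Let $\tilde E$ be a deformation as in the proof of
Lemma~\ref{lem:tangent}, and put $\tilde G=\phi(\tilde E)$. Near $x$, the
inclusion $\tilde G\subset\sigma^*\tilde G$ is a twist of
$(\sigma^2)^*\tilde\jmath$. By the functoriality of \eqref{eq:rigid}, it is a
pull-back under $\rho$. Hence the $L_1$-component of $\tilde G$ is zero. Near
$y$, the shtukas $\tilde G$ and $\tilde E$ are equal, so their
$L_2$-components agree.

(3) The fiber of $\Sht_I$ over $(x,y^{p^2})$ is the Frobenius twist
$M^{(p^2)}$, and the relative Frobenius $M\to M^{(p^2)}$ is $E\mapsto E_2$.
Define $\psi\colon M\to M^{(p^2)}$ by $\psi(E)=E[2,0](x)$. Then
$\psi(\phi(E))$ is equal to $E_2$ both outside $x$ and near $x$. So
$\psi\circ\phi$ is the relative Frobenius. It follows that $\phi$ is
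radicial, and it is finite since it is proper. It maps each component of $M$
onto a component, so it permutes the components and is surjective.

Let $F/F_0$ be the extension of function fields induced by $\phi$ on a
component. We have $F^{p^2}\subset F_0$ by the factorization above, and
$\dim_F\Omega_{F/F_0}=1$ by (2). Hence $F\neq F_0$, and $F=F_0F^p(s)$ for
some $s\in F$. Substituting this equality into itself, we get
$F=F_0F^{p^2}(s)=F_0(s)$. Since $s^{p^2}\in F_0$, the degree is $p$ or $p^2$.
\end{proof}

\begin{prop}\label{prop:numerical}
On every connected component $X$ of $M$, the classes $\omega_1$ and
$\omega_2$ are nef, and
\[
\omega_1^2=\omega_2^2=0,\qquad\omega_1\cdot\omega_2>0.
\]
In particular, $\Omega_X$ is nef and big, and $c_1(X)^2=2c_2(X)$.
\end{prop}

\begin{proof}
For $m\geq 1$, Lemma~\ref{lem:phi} gives
\[
(\phi^m)^*K_M\equiv p^{2m}\omega_1+\omega_2,\qquad
(\phi^m)^*(\omega_1+p^{2m}\omega_2)\equiv p^{2m}K_M.
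\]
Since $K_M$ is ample and $\phi$ is finite and surjective, both
$p^{2m}\omega_1+\omega_2$ and $\omega_1+p^{2m}\omega_2$ are ample. Dividing
by $p^{2m}$ and letting $m\to\infty$, we see that $\omega_1$ and $\omega_2$
are nef.

Take $m\geq 1$ with $\phi^m(X)=X$, and let $\delta$ be the degree of
$\phi^m|_X$. Then $1<\delta\leq p^{2m}$. On $X$, we have
$\delta\,\omega_1^2=p^{4m}\omega_1^2$ and $\delta\,\omega_2^2=\omega_2^2$.
Hence $\omega_1^2=\omega_2^2=0$, and $2\,\omega_1\cdot\omega_2=K_X^2>0$.
Finally, $\Omega_X=L_1^\vee\oplus L_2^\vee$ is nef and
$c_2(X)=\omega_1\cdot\omega_2$. It is big because its Segre number
$c_1(X)^2-c_2(X)$ is positive.
\end{proof}

\begin{prop}\label{prop:genus}
Every integral curve in $M$ has geometric genus at least $2$.
\end{prop}

\begin{proof}
Let $\Gamma\subset M$ be an integral curve, and let
$\nu\colon\tilde\Gamma\to M$ be its normalization. The homomorphism
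\[
d\nu\colon T_{\tilde\Gamma}\to\nu^*L_1\oplus\nu^*L_2
\]
is non-zero. The two summands have degrees $-\omega_1\cdot\Gamma\leq0$ and
$-\omega_2\cdot\Gamma\leq 0$, and the sum of these degrees is negative. Hence
$\tilde\Gamma$ is not rational. If it has genus $1$, then $T_{\tilde\Gamma}$
is trivial, and exactly one of the following holds:
\begin{enumerate}
\item[(i)] $\omega_1\cdot\Gamma=0$, and $d\nu$ has image in $\nu^*L_1$;
\item[(ii)] $\omega_2\cdot\Gamma=0$, and $d\nu$ has image in $\nu^*L_2$.
\end{enumerate}

Next we consider an integral curve $\Gamma_1\subset M$ and its image
$\Gamma_2=\phi(\Gamma_1)$. The map $\Gamma_1\to\Gamma_2$ is purely
inseparable, say of degree $e\geq1$, so the two curves have the same
geometric genus. We have $e=1$ if and only if $d\phi$ is non-zero on the
tangent line of $\Gamma_1$ at a general point. By the projection formula,
\begin{equation}\label{eq:proj}
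e\,(\omega_1\cdot\Gamma_2)=p^2(\omega_1\cdot\Gamma_1),\qquad
e\,(\omega_2\cdot\Gamma_2)=\omega_2\cdot\Gamma_1.
\end{equation}

Suppose that $M$ contains a curve of geometric genus $1$, and choose such a
curve $\Gamma$ for which the positive integer $K_M\cdot\Gamma$ is minimal. In
case (i), take $\Gamma_1=\Gamma$. Then $e>1$ by Lemma~\ref{lem:phi}~(2), and
\eqref{eq:proj} gives $K_M\cdot\Gamma_2=(K_M\cdot\Gamma)/e$. In case (ii),
take $\Gamma_1=\phi^{-1}(\Gamma)_{\mathrm{red}}$, which is integral because
$\phi$ is a homeomorphism. Then $\omega_2\cdot\Gamma_1=0$ by \eqref{eq:proj},
so $\Gamma_1$ also satisfies (ii). Hence $e=1$ by Lemma~\ref{lem:phi}~(2),
and $K_M\cdot\Gamma_1=(K_M\cdot\Gamma)/p^2$. Both cases contradict the
minimality.
\end{proof}

A morphism from an abelian surface onto a component of $M$ could be
inseparable, so the ampleness of $K_M$ does not by itself exclude it. We use
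the class $\omega_1$ instead.

\begin{prop}\label{prop:groupless}
Every morphism from an abelian variety to $M$ is constant.
\end{prop}

\begin{proof}
Suppose that $g\colon G\to M$ is a non-constant morphism from an abelian
variety. After composing with an isogeny, we may assume that $G$ is a product
of simple abelian varieties. Then $g$ is non-constant on a translate of some
factor, so we may assume that $G$ is simple.

A nef line bundle $N$ on $G$ is either numerically trivial or ample. Indeed,
the kernel of the associated homomorphism $G\to\widehat G$ is either $G$ or
finite. In the first case $N$ is algebraically trivial. In the second case
the top self-intersection number of $N$ is non-zero, so $N$ is nef and big,
and hence ample (see \cite[\S\S 6, 8, 16]{Mum}).

It follows that $g^*K_M$ is ample, so $g$ is finite. The case $\dim G=1$ is
excluded by Proposition~\ref{prop:genus}. Hence $g$ maps $G$ onto a component
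of $M$. By Proposition~\ref{prop:numerical}, the class $g^*\omega_1$ is nef,
has square zero, and has positive intersection with $g^*\omega_2$. So it is
neither ample nor numerically trivial, which is a contradiction.
\end{proof}

\section{A periodic point and its multiplier}\label{sec:fixed}

Here we use the double cover $C'$ to write down a point of $M$. It is induced
from the shtuka of rank one on $C'$ given by the function $u-\theta$.

We regard $\sD_\kk$ as a subsheaf of the constant sheaf
$D\otimes_{\Fp(z)}\kk(z)$, which contains the field $\kk(u)$. For a divisor
$\Delta$ on $C'_\kk$, put
\[
\sD\langle\Delta\rangle=\pi_*\sO(\Delta)\cdot\sD_\kk
\subset D\otimes_{\Fp(z)}\kk(z).
\]
Locally on $C_\kk$, the $\sB_\kk$-module $\pi_*\sO(\Delta)$ is generated by
one element of $\kk(u)^\times$. Hence $\sD\langle\Delta\rangle$ is a
$\sD$-bundle, and
\begin{equation}\label{eq:mult}
h\cdot\sD\langle\Delta\rangle=\sD\langle\Delta-\divi h\rangle
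\qquad(h\in\kk(u)^\times).
\end{equation}
As a left $\sB_\kk$-module, $\sD_\kk$ is torsion free, and hence locally free
of rank $2$. So, for $Q\in C'(\kk)$, the quotient
$\sD\langle\Delta+Q\rangle/\sD\langle\Delta\rangle$ is a $2$-dimensional
vector space on the reduced point $\pi(Q)$.

Let $Q_\theta$ be the point $u=\theta$. Then $\pi(Q_\theta)=y$ and
$\divi(u-\theta)=Q_\theta-x_\infty$. Since $\sD$ is defined over $\Fp$, we
have $\sigma^*\sD_\kk=\sD_\kk$. Therefore the diagram
\begin{equation}\label{eq:CM}
E:=\sD_\kk\ \subset\ \sD\langle x_\infty\rangle
\ \xleftarrow{\ u-\theta\ }\ \sD_\kk=\sigma^*E,
\end{equation}
in which $u-\theta$ acts by left multiplication, is a shtuka with pole $x$
and zero $y$. By Theorem~\ref{thm:LL}~(2), it has a structure $\iota$ of
level $I$. Let $P=(E,\iota)\in M(\kk)$. Since $x\notin I$, the function $u$
is a unit in the finite ring $H^0(I,\sB|_I)$. We choose $n\geq 1$ such that
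$u^n=1$ in this ring.

\begin{prop}\label{prop:fixed}
We have $\phi^n(P)=P$, and $d_P(\phi^n)$ acts on the fiber of $L_2$ at $P$ as
multiplication by $\theta^{2n}$.
\end{prop}

\begin{proof}
For the shtuka \eqref{eq:CM}, the map $\tau\circ\sigma^*\tau$ is left
multiplication by $(u-\theta)(u-\theta^p)$. By \eqref{eq:mult}, it identifies
$E_2$ with $\sD\langle 2x_\infty\rangle$ near $x$. Hence
$E[0,2]=\sD\langle 2x_\infty\rangle$, and
\[
\phi(E)=\sD\langle 2x_\infty-\pi^*x\rangle
=\sD\langle x_\infty-x_0\rangle=u\cdot\sD_\kk.
\]
Left multiplication by $u$ is right $\sD$-linear, is invariant under
$\sigma$, and commutes with $u-\theta$. So it is an isomorphism of shtukas
$E\to\phi(E)$. The functor $\phi$ does not change objects or morphisms
outside $x$. Thus, by iteration, we get an isomorphism of shtukas
\[
\gamma\colon\phi^n(E)\to E
\]
which is left multiplication by $u^{-n}$ outside $x$. It preserves $\iota$ by
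the choice of $n$. Hence $\phi^n(P)=P$.

By Lemma~\ref{lem:phi}~(2), the differential of $\phi^n$ is the identity of
$\Hom_\sD(B,B')$, if we regard the source as the fiber of $L_2$ at $E$ and
the target as the fiber of $L_2$ at $\phi^n(E)$. The two fibers are
identified with each other, as fibers at $P$, by $\gamma$. So $d_P(\phi^n)$
acts on $\Hom_\sD(B,B')$ by
\[
\xi\longmapsto u^{-n}\circ\xi\circ u^{n}.
\]
On $(\sigma^*E)|_y=\sD_\kk|_y$, left multiplication by $u$ satisfies
$(u-\theta)(u-\theta^{-1})=0$, and $B$ is the kernel of $u-\theta$. Hence $u$
acts by $\theta$ on $B$ and by $\theta^{-1}$ on the quotient $B'$. It follows
that $u^{-n}\circ\xi\circ u^n=\theta^{2n}\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:endo}]
Let $X$ be the connected component of $M$ containing $P$, and let
$\Phi=\phi^n|_X$. Property (1) of Theorem~\ref{thm:main} holds by
Propositions~\ref{prop:ample} and~\ref{prop:numerical}, and property (2)
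holds by Propositions~\ref{prop:genus} and~\ref{prop:groupless}. Statements
(a) and (b) follow from Lemma~\ref{lem:phi}, and (c) is
Proposition~\ref{prop:fixed}.
\end{proof}

\section{Unstable curves and entire curves}\label{sec:entire}

We return to the complete valued field $\kk$ of \S\ref{sec:intro}, now of
characteristic $p>0$. The following lemma is Poincar\'e's construction. Since
our endomorphism is not locally invertible, we include the proof.

\begin{lem}\label{lem:unstable}
Let $\Psi$ be an endomorphism of a smooth projective surface $Y$ over $\kk$,
and let $Q\in Y(\kk)$ be a fixed point. Assume that $d_Q\Psi$ has eigenvalues
$\lambda$ and $0$, with $|\lambda|>1$, and let $v$ be an eigenvector for
$\lambda$. Then there is a unique analytic map
$f\colon\A^{1,\an}\to Y^{\an}$ such that
\begin{equation}\label{eq:functional}
f(0)=Q,\qquad f'(0)=v,\qquad f(\lambda w)=\Psi(f(w)).
\end{equation}
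On some disc around $0$, the map $f$ is injective and $f'$ has no zero.
\end{lem}

\begin{proof}
Choose analytic coordinates $s=(s_1,s_2)$ centered at $Q$ in which
\[
\Psi(s)=\Lambda s+H(s),\qquad
\Lambda=\begin{bmatrix}\lambda&0\\0&0\end{bmatrix},
\]
where $H$ is a pair of convergent power series of order at least $2$. The
substitution $s\mapsto\kappa s$ multiplies the terms of degree $m$ in $H$ by
$\kappa^{m-1}$. Taking $|\kappa|$ small, we may assume that this formula for
$\Psi$ is valid on the closed unit bidisc, and that all coefficients of $H$
have absolute value at most $1$. After rescaling $w$, we may also assume that
$v=(1,0)$.

For a formal series $f_0(w)=\sum_{m\geq1}a_mw^m$ with $a_m\in\kk^2$ and
$a_1=v$, the functional equation says that, for each $m\geq 2$,
\[
(\lambda^m-\Lambda)\,a_m=
\text{the coefficient of $w^m$ in }H(a_1w+\dots+a_{m-1}w^{m-1}).
\]
Both diagonal entries of $\lambda^m-\Lambda$ have absolute value
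$|\lambda|^m>1$. So there is a unique formal solution, and by induction the
entries of all $a_m$ have absolute value at most $1$. Thus $f_0$ converges
for $|w|<1$, and $f_0(\lambda w)=\Psi(f_0(w))$ for $|w|<|\lambda|^{-1}$. The
first coordinate of $f_0$ is a series $w+O(w^2)$ with integral coefficients.
Hence it is injective on $|w|<1$, and its derivative has no zero there.

For $k\geq 0$, define an analytic map on the disc $|w|<|\lambda|^k$ by
\[
f_k(w)=\Psi^k\bigl(f_0(\lambda^{-k}w)\bigr).
\]
The functional equation of $f_0$ shows that $f_{k+1}$ extends $f_k$. These
discs exhaust $\A^{1,\an}$, so the $f_k$ glue to a solution $f$ of
\eqref{eq:functional}. Any solution has the Taylor series $f_0$ at $0$, and
is determined by its germ at $0$ through the functional equation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1.}
Choose $\theta\in\kk$ with $|\theta|>1$. It is transcendental over $\Fp$, so
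Theorem~\ref{thm:endo} gives $X$, $\Phi$ and $P$, and $X$ satisfies (1) and
(2). The eigenvalues of $d_P\Phi$ are $0$ and $\lambda=\theta^{2n}$. By
Lemma~\ref{lem:unstable}, there is an entire curve
$f\colon\A^{1,\an}\to X^{\an}$ with
\[
f(0)=P,\qquad f(\lambda w)=\Phi(f(w)).
\]

\emph{Step 2.}
Suppose that $f(w_1)=f(w_2)$ with $w_1,w_2\in\kk$. Since $\Phi$ is injective,
we have $f(\lambda^{-k}w_1)=f(\lambda^{-k}w_2)$ for all $k\geq0$. For large
$k$, both arguments lie in a disc on which $f$ is injective. Hence
$w_1=w_2$.

Differentiating the functional equation, we obtain
\begin{equation}\label{eq:derivative}
\lambda f'(\lambda w)=d\Phi(f'(w)).
\end{equation}
The image of $d\Phi$ lies in $L_2$, so $f'(w)$ lies in $L_2$ for every $w$.
Since $d\Phi$ is injective on each fiber of $L_2$, and $f'$ has no zero near
$0$, it follows from \eqref{eq:derivative} that $f'$ has no zero at all.

\emph{Step 3.}
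Let $Z\subset X$ be the Zariski closure of $f(\kk)$, with the reduced
structure. The inverse image under $f$ of a Zariski closed set is either all
of $\kk$ or finite in each bounded disc. Hence $Z$ is irreducible. It has
positive dimension, and $\Phi(Z)=Z$.

Suppose that $Z$ is a curve. For all but finitely many $w$, the point $f(w)$
is smooth on $Z$, and $f'(w)$ spans the tangent line there. By
\eqref{eq:derivative}, $d\Phi$ does not vanish on this line. So the purely
inseparable map $\Phi|_Z\colon Z\to Z$ is birational, and it induces an
automorphism of the normalization of $Z$. By (2), the normalization has genus
at least $2$, so its automorphism group is finite. Thus $\Phi^m|_Z=\id_Z$ for
some $m\geq1$. This gives $f(\lambda^mw)=f(w)$ for all $w$, which contradicts
Step~2. Therefore $Z=X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
Let $X$ be as in Theorem~\ref{thm:main}, and let $\Gamma$ be a smooth
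projective curve of genus $2$. Then $X\times\Gamma^{d-2}$ has ample canonical
bundle and has an entire curve. A morphism to it from $\PP^1$ or from an
abelian variety is constant, since its projection to each factor is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Take $X$, $\Phi$, $P$ and $f$ as in the proof of Theorem~\ref{thm:main}. Let
$g\colon Y\to X$ be a connected finite \'etale cover, and let $Q\in Y(\kk)$
lie above $P$. Since $\Phi$ is a universal homeomorphism, it induces an
automorphism of the \'etale fundamental group $\pi_1(X,P)$
\cite[Expos\'e~IX, 4.10]{SGA1}. This group is topologically finitely
generated \cite[Expos\'e~X, 2.9]{SGA1}, so it has only finitely many open
subgroups of each index. Hence some power $\Phi^m$ with $m\geq 1$ preserves
the subgroup $\pi_1(Y,Q)$. So there is a morphism $\Psi\colon Y\to Y$ with
$g\circ\Psi=\Phi^m\circ g$ and $\Psi(Q)=Q$.

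Since $g$ is \'etale, $d_Q\Psi$ has eigenvalues $\lambda^m$ and $0$. We apply
Lemma~\ref{lem:unstable} to $\Psi$ and the vector $(d_Qg)^{-1}f'(0)$, and we
obtain an entire curve $\tilde f$ in $Y$ with $\tilde f(0)=Q$. Both
$g\circ\tilde f$ and $f$ solve \eqref{eq:functional} for the endomorphism
$\Phi^m$ and the vector $f'(0)$. By uniqueness, $g\circ\tilde f=f$. The image
of $\tilde f$ is Zariski dense, because that of $f$ is Zariski dense and $Y$
is an irreducible surface.
\end{proof}

\begin{rem}\label{rem:field}
The scheme $M$ and the morphism $\phi$ are defined over $\Fp(\theta)$. Hence
$X$, $\Phi$ and $P$ are defined over a finite extension $k_0\subset\kk$ of
$\Fp(\theta)$. Since $|\theta|>1$, the closure of $k_0$ in $\kk$ is a finite
extension of the local field $\Fp((1/\theta))$. All choices in the proof of
Lemma~\ref{lem:unstable} can be made over this closure, so $f$ is defined
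over it.
\end{rem}

\end{document}
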